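\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\uin}{u^{\mathrm{in}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Non-uniqueness in law at the Lions exponent]{Non-uniqueness in law of the Navier-Stokes equations up to and including the Lions exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Navier-Stokes equations on the $n$-dimensional torus, $n\geq2$, with diffusion $(-\Delta)^m$, any Lipschitz Hilbert-Schmidt noise coefficient and any initial datum of finite energy. We prove that solutions with paths in $C_tL^2_x$ are unique in law if and only if $m>\frac{n+2}{4}$. For every other $m>0$ there is a continuum of global, probabilistically strong solutions with pairwise singular laws. The failure at the Lions exponent $m=\frac{n+2}4$ itself is new even without noise. It covers $m=\frac54$ in dimension three and the classical Navier-Stokes equations in dimension two.
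\end{abstract}
\maketitle

\section{Introduction}

The generalized Navier-Stokes equations on $\T^n=[-\pi,\pi]^n$, $n\geq2$, are
\begin{equation}\label{GNS}
\partial_tu+(-\Delta)^mu+\Div(u\otimes u)+\nabla\pi=0,\qquad\nabla\cdot u=0 .
\end{equation}
Their scaling preserves the kinetic energy exactly when $m$ is the Lions exponent
\[
m_*\triangleq\frac{n+2}4 .
\]
For $m\geq m_*$, Lions \cite{L69} obtained uniqueness among solutions of finite energy and finite dissipation, that is, in $L^\infty_tL^2_x\cap L^2_tH^m_x$. We are concerned with the larger class of weak solutions, by which we mean distributional solutions in $C_tL^2_x$.

In dimension three, Buckmaster and Vicol \cite{BV19} showed by convex integration that weak solutions are not unique when $m=1$. Luo and Titi \cite{LT20} and Buckmaster, Colombo and Vicol \cite{BCV22} reached all $m\in[1,\frac54)$, and Romito and Triggiano \cite{RT24} reached a logarithmically supercritical diffusion. For $m\geq m_*$, non-uniqueness is known in spaces that are supercritical or of negative regularity \cite{CH26,CL23,LQZZ22}. In particular, Cheskidov and Luo \cite{CL23} proved it in $C_tL^p_x$, $p<2$, when $n=2$ and $m=m_*=1$. On the positive side, for $m=1$ uniqueness holds in $C_tL^n_x$ if $n\geq3$ \cite{FLT00,LM01}, which Fujii \cite{F26} showed to be sharp, and in the Lorentz class $C_tL^{2,1}_x$ if $n=2$ (see \cite{R26}). To our knowledge the class $C_tL^2_x$ at $m=m_*$ has not been settled in any dimension, although it is often counted on the side of uniqueness (see Remark \ref{folklore}).

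We study the stochastic equations
\begin{equation}\label{SNS}
du+[(-\Delta)^mu+\Div(u\otimes u)+\nabla\pi]\,dt=G(u)\,dB,\qquad\nabla\cdot u=0,\qquad u(0)=\uin .
\end{equation}
For $n=3$ and $m=1$, Hofmanov\'a, Zhu and Zhu \cite{HZZ24} proved non-uniqueness in law for additive noise, for linear multiplicative noise and, using rough paths, for nonlinear noise of cylindrical type. Yamazaki \cite{Y20} proved it for $m\in(\frac{13}{20},\frac54)$, with either a sufficiently smooth additive noise or the noise $u\,dB$, and with an initial datum produced by the construction. Small exponents are treated in \cite{RS21,Y21}. For additive noise, global probabilistically strong solutions from prescribed data were found in \cite{HZZ23}. Cheskidov, Zeng and Zhang \cite{CZZ24} obtained such solutions in $C_tL^2_x$ for every $L^2$ datum, and indicated the extension to $m\in[1,\frac54)$. Cao, Zeng and Zhang \cite{CaZZ24} went beyond $\frac54$ in supercritical spaces.

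We determine the exact range of $m$ for which uniqueness in law fails in $C_tL^2_x$. The range is $0<m\leq m_*$, whatever the dimension, the initial datum and the Lipschitz coefficient $G$.

\section{Statement of main results}

Let $L^2_\sigma$ be the space of divergence-free fields in $L^2(\T^n)$, and let $B$ be a cylindrical Wiener process on a separable Hilbert space $\mathfrak U$. Our only hypothesis on the noise is that
\begin{equation}\label{G}
G:L^2_\sigma\to L_2(\mathfrak U,L^2_\sigma)\quad\text{is Lipschitz},
\end{equation}
where $L_2$ denotes the Hilbert-Schmidt operators. This includes $G=0$, every additive noise of trace class, and $u\,dB$. A \emph{solution} of \eqref{SNS} is an adapted process with paths in $C([0,\infty);L^2_\sigma)$, on some stochastic basis carrying $B$, that satisfies \eqref{SNS} against smooth divergence-free test fields. It is \emph{probabilistically strong} if it is adapted to the augmented filtration of $B$. We write $|x|$ for the distance from $x\in\T^n$ to the origin and $\varrho(x)\triangleq\min\{|x|,1\}$.

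\subsection{The case of the Lions exponent}

\begin{theorem}\label{singular}
Let $n\geq2$ and $m=m_*$. There are a continuous $2\pi$-periodic curve $X:\R\to\R^n$ and a constant $C$ with the following property. For every sufficiently large $\tau_0$, \eqref{GNS} has a mean-zero weak solution $U\in C(\R;L^2_\sigma)$, $2\pi$-periodic in time, such that for all $t$, all $x\ne0$ and all $r\in(0,1]$,
\begin{equation}\label{Ubounds}
|U(t,X(t)+x)|\leq\frac{C\varrho(x)^{-n/2}}{\tau_0-\log\varrho(x)},\qquad\int_{|x|<r}|U(t,X(t)+x)|^2dx\geq\frac{C^{-1}}{\tau_0-\log r}.
\end{equation}
If $n\geq3$, then $X=0$ and $U$ does not depend on time.
\end{theorem}

\begin{theorem}\label{critical}
Let $n\geq2$ and $m=m_*$, assume \eqref{G}, and let $\uin\in L^2_\sigma$. Then \eqref{SNS} has a family $\{u^c\}_{c\in[0,1]}$ of probabilistically strong solutions such that, for every $T>0$,
\begin{enumerate}
\item[(a)] $\E\sup_{t\leq T}\|u^c(t)\|_{L^2}^p<\infty$ for all $p\in[1,\infty)$;
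\item[(b)] the laws of the $u^c$ on $C([0,T];L^2_\sigma)$ are pairwise singular.
\end{enumerate}
\end{theorem}

\begin{remark}\label{folklore}
With $G=0$ and $n=2$, every $L^2$ datum of the classical Navier-Stokes equations has a continuum of weak solutions in $C_tL^2_x$. Uniqueness in this class is described as known in the abstract of \cite{CL23}, and $m=\frac54$, $n=3$ is placed on the well-posed side for continuous-energy solutions in \cite[Section 1.4]{CZZ24}. These statements need an additional hypothesis such as $u\in L^2_tH^m_x$. The non-uniqueness theorems of those papers are not affected. The usual perturbative uniqueness proof would require \eqref{Dlin} below with $s=0$, and hence the false embedding $L^1\subset H^{-n/2}$.
\end{remark}

\begin{remark}
Theorem \ref{singular} does not use convex integration. A stress $s\,e_1\otimes e_1$ concentrated at a point drives a flow of size $s|x|^{-n/2}$. That flow carries a stress $\kappa s^2e_1\otimes e_1$, modulo pressure, per unit of $\tau=\tau_0-\log|x|$. It sustains itself if $s(\tau)=\kappa\int_\tau^\infty s^2$, and the solution $s=1/(\kappa\tau)$ is square integrable. For a point at rest $\kappa$ contains the factor $n-2$, so in the plane we move the point along a Weierstrass curve.

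The logarithm is the one familiar from the doubly critical semilinear heat equation \cite{A83,NS85,T02}, and moving singularities of semilinear heat equations appear in \cite{SY09}. Passing from a singular steady state to non-uniqueness by adding a dissipative correction is the strategy of \cite{F26}, where the steady states are of a different kind.
\end{remark}

\subsection{The case below the Lions exponent}

\begin{theorem}\label{below}
Let $n\geq2$ and $0<m<m_*$, assume \eqref{G}, and let $\uin\in L^2_\sigma$. Then the conclusion of Theorem \ref{critical} holds. In addition $\E\int_0^T\|u^c\|^2_{H^\gamma}dt<\infty$ for all $T$, with some $\gamma=\gamma(n,m)>0$.
\end{theorem}

For $n=3$ the laws of these solutions are martingale solutions in the sense of \cite[Definition 4.1]{Y20}. Thus Theorem \ref{below} contains the non-uniqueness in law of \cite[Theorems 2.2 and 2.4]{Y20}. The new point in its proof is that convex integration can produce a solution that depends on the forcing path in a \emph{Lipschitz} and non-anticipating way, so that \eqref{SNS} is solved by Picard iteration. We use the intermittent jets of \cite{BCV22} and add them one direction at a time, as in Nash \cite{N54}. As in \cite{CZZ24}, a time-dependent regularization makes the stress vanish at $t=0$.

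\subsection{Sharpness}

\begin{theorem}\label{unique}
Let $n\geq2$, assume \eqref{G}, and let $\uin\in L^2_\sigma$. If $m>m_*$, then \eqref{SNS} has a solution, and it is unique path-wise and in law. If $m=m_*$, the same is true among solutions with paths in $L^2_{\mathrm{loc}}([0,\infty);H^\gamma)$, for any fixed $\gamma\in(0,m]$.
\end{theorem}

\begin{remark}
So the range of $m$ is optimal, and the Sobolev regularity in Theorem \ref{below} cannot be kept at $m_*$. We make no claim about the Leray-Hopf class, in which uniqueness holds at $m_*$. For non-uniqueness in that class see \cite{ABC22,BJLZ23} with an external force and \cite{HQSZ26,HWY25} for the unforced deterministic equations with $n=3$, $m=1$. Transport noise does not satisfy \eqref{G}.
\end{remark}

\section{Preliminaries}

Implicit constants depend only on $n$, $m$, $G$ and the displayed exponents. We set $A\triangleq(-\Delta)^m$ and $(\Div M)_i\triangleq\sum_j\partial_jM_{ij}$. We denote by $\PP$ the Leray projection, by $\PP_{\neq0}$ and $\PP_{<r}$ the projections onto the frequencies $k\neq0$ and $|k|<r$, and by $\Delta_j$, $j\geq0$, smooth Littlewood-Paley blocks with sum $\PP_{\neq0}$. We fix a smooth non-decreasing $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put
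\[
\cD(f,g)(t)\triangleq-\int_0^te^{-(t-s)A}\PP\Div(f\otimes g)\,ds,\qquad Z_\Psi(t)\triangleq\int_0^te^{-(t-s)A}\Psi\,dB .
\]
Testing with Fourier modes shows that \eqref{SNS} is equivalent to
\begin{equation}\label{mild}
u=e^{-tA}\uin+\cD(u,u)+Z_{G(u)} .
\end{equation}

The following estimates are on $[0,T]$, with constants that are uniform for bounded $T$. Let $\mathcal E\triangleq C_tL^2\cap L^2_tH^m$, which embeds in $L^4_tH^{m/2}$. Recall that $H^a\cdot H^b\subset H^{a+b-n/2}$ if $a,b<\frac n2$ and $a+b>0$. Since $m_*-\frac n2=1-m_*$, this and the linear energy estimate give, for $m\geq m_*$,
\begin{equation}\label{Dquad}
\|\Div(f\otimes g)\|_{H^{-m}}\lesssim\|f\|_{H^{m_*/2}}\|g\|_{H^{m_*/2}},\qquad\|\cD(f,g)\|_{\mathcal E}\lesssim\|f\|_{L^4_tH^{m_*/2}}\|g\|_{L^4_tH^{m_*/2}} .
\end{equation}
By maximal regularity \cite{dS64}, convolution with $e^{-tA}$ maps $L^p_tH^a$ to $L^p_tH^{a+2m}$ for $1<p<\infty$. Hence
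\begin{equation}\label{Dlin}
\|\cD(f,g)\|_{L^p_tH^{s+2(m-m_*)}}\lesssim\|f\|_{L^\infty_tL^2}\|g\|_{L^p_tH^s},\qquad0<s<\tfrac n2,
\end{equation}
and likewise for $\cD(g,f)$. Finally, It\^o's formula and the factorization method \cite[Section 5.3]{DZ14} give, for $\alpha>0$ with $\alpha(1+\frac1{2m})<\frac38$,
\begin{equation}\label{conv}
\E\|Z_\Psi\|^2_{\mathcal E}\lesssim\E\int_0^T\|\Psi\|_{L_2}^2dt,\qquad\E\|Z_\Psi\|^8_{C^\alpha_tH^\alpha}\lesssim\E\int_0^T\|\Psi\|^8_{L_2}dt .
\end{equation}
Sections \ref{sec:crit} and \ref{sec:below} are independent, and each has its own local notation.

\section{Proof in the case of the Lions exponent}\label{sec:crit}

In this section $m=m_*$ and $\beta\triangleq2m=1+\frac n2$.

\subsection{Proof of Theorem \ref{critical} assuming Theorem \ref{singular}}

Let $T_0\leq1$, $Y\triangleq L^4(0,T_0;H^{m/2})$ and $\mathcal Y\triangleq Y\cap C([0,T_0];L^2_\sigma)$. We claim that
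\begin{equation}\label{DU}
\|\cD(U,w)\|_{\mathcal Y}+\|\cD(w,U)\|_{\mathcal Y}\lesssim\tau_0^{-1/2}\|w\|_Y .
\end{equation}
By \eqref{Ubounds}, $\|U(t)\|_{L^2}\lesssim\tau_0^{-1/2}$, so \eqref{Dlin} bounds the $Y$-norms. For the $C_tL^2$-norms, let $U_j$, $j\geq0$, be the restriction of $U$ to $\{2^{-j-1}<\varrho(x-X(t))\leq2^{-j}\}$. Then $\|U_j(t)\|_{L^a}\lesssim(\tau_0+j)^{-1}2^{jn(\frac12-\frac1a)}$. Also $H^{m/2}\subset L^p$ with $\frac1p=\frac12-\frac m{2n}\in[\frac14,\frac38)$. Take $\frac1a=\frac38$ if $j\leq k$ and $\frac1a=\frac58$ if $j>k$. The inequalities of Bernstein and H\"older give
\[
\|\Delta_k\cD(U_j,w)\|_{C_tL^2}\lesssim2^{k(1-\frac{3m}2+\frac na+\frac np-\frac n2)}\|U_j\|_{L^\infty_tL^a}\|w\|_{L^4_tL^p}\lesssim\frac{2^{-n|k-j|/8}}{\tau_0+j}\|w\|_Y .
\]
The same holds for $\cD(w,U_j)$. Summing in $j$ and taking the $\ell^2$-norm in $k$ proves \eqref{DU}.

For $c\in[0,1]$ let $U^c(t,x)\triangleq U(t,x-ce_2)$. We truncate the nonlinearity as in \cite{dBD99}. For $\delta>0$ let $w^\delta\triangleq\zeta_ww$, where $\zeta_w(t)\triangleq1-\chi(\delta^{-1}\|w\|_{L^4(0,t;H^{m/2})})$. Then $\|w^\delta\|_Y\leq2\delta$ and $\|w_1^\delta-w_2^\delta\|_Y\lesssim\|w_1-w_2\|_Y$. For the second bound, label the two functions so that the norm of $w_1$ reaches $2\delta$ no later than that of $w_2$, and write the difference as $\zeta_{w_1}(w_1-w_2)+(\zeta_{w_1}-\zeta_{w_2})w_2$. By \eqref{Dquad}, \eqref{conv} and \eqref{DU}, the map
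\[
w\mapsto e^{-tA}(\uin-U^c(0))+\cD(U^c,w)+\cD(w,U^c)+\cD(w^\delta,w^\delta)+Z_{G(U^c+w)}
\]
acts on the adapted processes in $L^2(\Omega;\mathcal Y)$ with Lipschitz constant $O(\tau_0^{-1/2}+\delta+T_0^{1/2})$. We choose the parameters so that it is a contraction, and call its fixed point $w$.

Let $\mathfrak t>0$ be the first time at which $t=T_0$, or $\|w\|_{L^4(0,t;H^{m/2})}=\delta$, or $\|w(t)-w(0)\|_{L^2}=1$. Then $u^c\triangleq U^c+w$ solves \eqref{mild} on $[0,\mathfrak t]$, where its $L^2$-norm has a deterministic bound. After $\mathfrak t$ we continue it by the solution of Lemma \ref{energy} with datum $u^c(\mathfrak t)$ and noise $B(\mathfrak t+\cdot)-B(\mathfrak t)$. This gives a probabilistically strong solution satisfying (a).

The law of $u^c$ is carried by the Borel set of paths $u$ such that $u-U^c\in L^4(0,t;H^{m/2})$ for some $t\in(0,T]$. By \eqref{Ubounds}, $U^c(t)$ is bounded away from $X(t)+ce_2$, and near that point it belongs to no $L^p$ with $p>2$. Hence $U^c(t)-U^{c'}(t)\notin H^{m/2}$ for all $t$ when $c\neq c'$. These Borel sets are therefore disjoint, which proves (b). \qed

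\subsection{Proof of Theorem \ref{singular} assuming Proposition \ref{positive}}

\subsubsection{The moving frame}
If $n\geq3$ we take $X=0$. If $n=2$ we take
\[
X(t)\triangleq\epsilon W(t)e_1,\qquad W(t)\triangleq\sum_{j\geq0}4^{-j}\cos(16^jt).
\]
Since $W\in C^{1/2}$, in both cases $|X(t)-X(t')|\leq\frac14|t-t'|^{1/\beta}$ once $\epsilon$ is small.

Let $K(\sigma,\cdot)$ be the kernel of $-e^{-\sigma A}\PP\Div$ for $\sigma>0$, and $K\triangleq0$ for $\sigma\leq0$. It maps matrices to vectors and annihilates the identity matrix. Poisson summation gives, for $\sigma>0$ and every $N$,
\begin{equation}\label{Kj}
|\partial_\sigma^a\nabla^b\Delta_jK(\sigma,x)|\lesssim2^{j(n+1+a\beta+b)}\big(1+2^j(\sigma^{1/\beta}+|x|)\big)^{-N}.
\end{equation}
Summing in $j$ we get $|\partial_\sigma^a\nabla^bK|\lesssim(\sigma^{1/\beta}+|x|)^{-(n+1+a\beta+b)}$. Define
\[
K_t(\sigma,x)\triangleq K(\sigma,x+X(t)-X(t-\sigma)).
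\]
The shift changes $\sigma^{1/\beta}+|x|$ by at most a constant factor. As $n+1-\beta=\frac n2$ and $\frac{n+1}\beta\geq\frac32$, we obtain, uniformly in $t$,
\begin{align}
\int_0^\infty\Big(|K_t(\sigma,x)|\,(1+\sigma|x|^{-\beta})^{\frac14}+|x|\,|\nabla K_t(\sigma,x)|\Big)d\sigma&\lesssim|x|^{-\frac n2},\label{K1}\\
\int_\R|K_t(\sigma,x)-K_t(\sigma-h,x)|\,d\sigma&\lesssim h^{\frac1\beta}|x|^{-\frac n2-1},\qquad0<h\leq|x|^\beta.\label{K2}
\end{align}
In \eqref{K2} the range $\sigma\leq h$ contributes $O(h|x|^{-n-1})$. For $\sigma>h$ we use the mean value theorem, since the two arguments of $K$ differ by $h$ in time and by at most $h^{1/\beta}$ in space.

We will solve
\begin{equation}\label{Veq}
V=\mathcal K(V\otimes V),\qquad\mathcal KF(t,x)\triangleq\int_0^\infty\!\!\int_{\T^n}K_t(\sigma,x-y)F(t-\sigma,y)\,dy\,d\sigma .
\end{equation}
Then $U(t,x)\triangleq V(t,x-X(t))$ satisfies
\begin{equation}\label{Ueq}
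U(t)=-\int_0^\infty e^{-\sigma A}\PP\Div(U\otimes U)(t-\sigma)\,d\sigma,
\end{equation}
so it is a mean-zero, divergence-free distributional solution of \eqref{GNS}. The leading term of $V$ will be a multiple of the flow driven by a point stress,
\[
H(t,x)\triangleq\int_0^\infty K_t(\sigma,x)E\,d\sigma,\qquad E\triangleq e_1\otimes e_1 .
\]
By \eqref{K1}, $|H|\lesssim|x|^{-n/2}$.

\begin{proposition}\label{positive}
If $\epsilon>0$ is small, there is $D\geq1$ such that for all $t\in\R$ and $r\in(0,1]$,
\[
\int_{re^{-D}<|y|<r}(H_1^2-H_2^2)(t,y)\,dy\geq1 .
\]
\end{proposition}

We fix such $\epsilon$ and $D$. The constants below may depend on them, but not on $\tau_0\geq1$.

\subsubsection{Reduction to the stress near the singular point}
Set $\tau(x)\triangleq\tau_0-\log\varrho(x)$ and
\[
\mathcal NF(t,x)\triangleq\mathcal KF(t,x)-\int_0^\infty K_t(\sigma,x)\int_{|y|<\varrho(x)}F(t-\sigma,y)\,dy\,d\sigma .
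\]

\begin{lemma}\label{remainder}
If $|F|\leq\varrho^{-n}\tau^{-2}$, then $|\mathcal NF|\lesssim\varrho^{-n/2}\tau^{-2}$.
\end{lemma}

\begin{proof}
Write $\varrho=\varrho(x)$ and $\tau=\tau(x)$, and use \eqref{K1} throughout. On $|y|<\varrho/2$ we have $\tau(y)\geq\tau$, and the difference of the two kernels contributes at most a constant times
\[
\varrho^{-\frac n2-1}\tau^{-2}\int_{|y|<\varrho}|y|^{1-n}dy\lesssim\varrho^{-\frac n2}\tau^{-2}.
\]
The part $\varrho/2\leq|y|<\varrho$ of the subtracted term obeys the same bound. On $|y|\geq\varrho/2$ we have $\tau/\tau(y)\lesssim(|y|/\varrho)^{1/4}$. So the rest of $\mathcal KF$ is at most a constant times
\[
\tau^{-2}\varrho^{-\frac12}\int_{\T^n}|x-y|^{-\frac n2}|y|^{\frac12-n}dy\lesssim\varrho^{-\frac n2}\tau^{-2}.\qedhere
\]
\end{proof}

We now also use $\tau\geq\tau_0$ as an independent variable, with $r(\tau)\triangleq e^{\tau_0-\tau}$. Put
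\[
q[V](t,\tau)\triangleq r(\tau)\int_{|y|=r(\tau)}(V_1^2-V_2^2)(t,y)\,dS(y).
\]
Call $V$ \emph{symmetric} if $V(t,Ox)=OV(t,x)$ for all signed permutations $O$ of the coordinates $x_2,\dots,x_n$. The field $H$ is symmetric, and so are $\mathcal K(V\otimes V)$ and $\mathcal N(V\otimes V)$ when $V$ is. For symmetric $V$,
\begin{equation}\label{sym}
\int_{|y|<r(\tau)}V\otimes V\,dy=\Big(\int_\tau^\infty q[V]\,d\tau'\Big)E+\text{a multiple of the identity}.
\end{equation}

The next two devices are needed only for $n=2$. For $n\geq3$ all functions are independent of $t$, so that $P_\tau$ is the identity and $[\,\cdot\,]_\tau=0$. Let $I_k\triangleq[\tau_0+(k-1)D,\tau_0+kD)$ for $k\geq1$. For $\tau\in I_k$ let $P_\tau f(t,\tau)$ be the average of $f(t-h,\tau)$ over $0<h<e^{-\beta kD}$. This window is at most $r(\tau)^\beta$ and is comparable to it. Let
\[
[f]_\tau\triangleq\sup_{t\neq t'}|f(t,\tau)-f(t',\tau)|\Big(\frac{r(\tau)^\beta}{|t-t'|}\Big)^{\frac14}.
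\]
Directly from the definitions,
\begin{equation}\label{osc}
[P_\tau f]_\tau\lesssim\sup_t|f(t,\tau)|,\qquad\Big[\int_{\tau_0}^\tau f\,d\tau'\Big]_\tau\leq\int_{\tau_0}^\tau e^{-\frac\beta4(\tau-\tau')}[f]_{\tau'}\,d\tau' .
\end{equation}
Define
\[
\kappa\triangleq P_\tau q[H],\qquad s_0(t,\tau)\triangleq\Big(\tau_0+\int_{\tau_0}^\tau\kappa(t,\tau')\,d\tau'\Big)^{-1}.
\]
Then $|\kappa|+[\kappa]_\tau\lesssim1$. Since $P_\tau$ does not change within $I_k$, Proposition \ref{positive} gives $\int_{I_k}\kappa\,d\tau\geq1$ for all $t$. Hence, for large $\tau_0$,
\begin{equation}\label{s0}
\tau^{-1}\lesssim s_0\lesssim\tau^{-1},\qquad[s_0^{-1}]_\tau\lesssim1,\qquad[s_0]_\tau\lesssim\tau^{-2}.
\end{equation}

\subsubsection{The fixed point}
Consider pairs of Borel functions $\eta(t,\tau)\in\R$ and $v(t,x)\in\R^n$, $x\neq0$, with $v$ symmetric. We take them $2\pi$-periodic in $t$ if $n=2$ and independent of $t$ if $n\geq3$. Those for which
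\[
\|(\eta,v)\|\triangleq\sup\tau^{\frac32}|\eta|+\sup\tau^{\frac{15}8}[\eta]_\tau+\sup\varrho^{\frac n2}\tau^{\frac74}|v|
\]
is finite form a Banach space. For $(\eta,v)$ in its closed unit ball put
\[
s\triangleq s_0+\eta,\qquad V(t,x)\triangleq s(t,\tau(x))H(t,x)+v(t,x),\qquad g\triangleq P_\tau q[V]-\kappa s^2,
\]
and define
\begin{align}
\tilde\eta&\triangleq-s_0^2\int_{\tau_0}^\tau s_0^{-2}(\kappa\eta^2+g)\,d\tau',\label{eta}\\
\tilde v(t,x)&\triangleq\mathcal N(V\otimes V)(t,x)+\int_0^\infty K_t(\sigma,x)E\int_{\tau(x)}^\infty\big(q[V]-P_{\tau'}q[V]\big)(t-\sigma,\tau')\,d\tau'\,d\sigma\notag\\
&\qquad+\int_0^\infty K_t(\sigma,x)E\,\big(s(t-\sigma,\tau(x))-s(t,\tau(x))\big)\,d\sigma.\label{v}
\end{align}
We have $|s|\lesssim\tau^{-1}$, $[s]_\tau\lesssim\tau^{-15/8}$, $|V|\lesssim\varrho^{-n/2}\tau^{-1}$ and $|q[V]|\lesssim\tau^{-2}$. By \eqref{osc} it follows that $[g]_\tau\lesssim\tau^{-2}$. Moreover,
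\[
g=P_\tau\big(q[V]-s^2q[H]\big)+\big(P_\tau(s^2q[H])-s^2P_\tau q[H]\big),
\]
so $|g|\lesssim\tau^{-1}\tau^{-7/4}+[s^2]_\tau\lesssim\tau^{-11/4}$. The integrand in \eqref{eta} is therefore $O(\tau^{-3/4})$, and its seminorm is $O(1)$. By \eqref{osc} and \eqref{s0},
\[
|\tilde\eta|\lesssim\tau^{-\frac74},\qquad[\tilde\eta]_\tau\lesssim\tau^{-2}+\tau^{-3}\tau^{\frac14}\lesssim\tau^{-2}.
\]
The first term of \eqref{v} is $O(\varrho^{-n/2}\tau^{-2})$ by Lemma \ref{remainder}. In the second we move the time shift in $P_{\tau'}$ onto the kernel and use \eqref{K2}. This bounds it by a constant times
\[
\varrho^{-\frac n2-1}\int_\tau^\infty r(\tau')\tau'^{-2}d\tau'\leq\varrho^{-\frac n2}\tau^{-2}.
\]
The third is $O(\varrho^{-n/2}[s]_\tau)=O(\varrho^{-n/2}\tau^{-15/8})$ by \eqref{K1}. Altogether,
\[
\|(\tilde\eta,\tilde v)\|\lesssim\tau_0^{-1/8}.
\]
The map $(\eta,v)\mapsto(\tilde\eta,\tilde v)$ is a polynomial of degree two. By polarization, its Lipschitz constant on the unit ball is also $O(\tau_0^{-1/8})$. For large $\tau_0$ it thus has a fixed point.

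At the fixed point, \eqref{eta} and $\partial_\tau s_0=-\kappa s_0^2$ give $\partial_\tau s=-\kappa s^2-g=-P_\tau q[V]$. As $s\to0$ when $\tau\to\infty$, we get $s=\int_\tau^\infty P_{\tau'}q[V]\,d\tau'$. We insert this in \eqref{v} and use \eqref{sym}. The result is $v=\mathcal K(V\otimes V)-sH$, which is \eqref{Veq}.

The upper bound in \eqref{Ubounds} has been shown. If $\tau_k$ is the left end of $I_k$, then $q[V]=s_0(t,\tau_k)^2q[H]+O(\tau_k^{-5/2})$ on $I_k$. So $\int_{I_k}q[V]\,d\tau\gtrsim\tau_k^{-2}$, and summing over $k$ gives the lower bound. Finally, $K\in L^1(\R\times\T^n)$ and $U\otimes U\in L^\infty_tL^1$, so \eqref{Ueq} shows that $U\in C(\R;L^1)$. The functions $|U(t)|^2$ are uniformly integrable by the upper bound, and hence $U\in C(\R;L^2)$. \qed

\subsection{Proof of Proposition \ref{positive}}

By \eqref{Kj}, $|\Delta_jH(t,y)|\lesssim2^{jn/2}(1+2^j|y|)^{-n}$. The $L^2$-norm of $\Delta_jH$ is therefore $O(1)$ on $\T^n$, $O((2^j\rho)^{n/2})$ on $\{|y|<\rho\}$, and $O((2^j\rho)^{-n/2})$ on $\{|y|>\rho\}$. Summing in $j$ gives
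\[
\|1_{\{|y|>\rho\}}H-\PP_{<1/\rho}H\|_{L^2}\lesssim1,\qquad0<\rho\leq1 .
\]
The $L^2$-norm of $H$ on the annulus is $O(\sqrt D)$. At the cost of an error $O(\sqrt D)$ in the integral, we may thus replace the restriction to the annulus by the projection onto $r^{-1}\leq|k|<e^Dr^{-1}$.

With $\omega=k/|k|$ we have $\int_{\T^n}He^{-ik\cdot y}dy=-i|k|^{-n/2}\omega_1(e_1-\omega_1\omega)\,\theta(t,k)$, where
\[
\theta(t,k)\triangleq|k|^\beta\int_0^\infty e^{-\sigma|k|^\beta}e^{ik\cdot(X(t)-X(t-\sigma))}d\sigma .
\]
For real $k\neq0$, $|\theta|\leq1$ and $|\nabla_k\theta|\lesssim|k|^{-1}$. The lattice sum in Parseval's identity therefore differs from the corresponding integral by $O(1)$. Hence the quantity to be estimated is
\[
(2\pi)^{-n}\int_{1/r}^{e^D/r}\Big(\int_{\mathbb S^{n-1}}\Theta(\omega)|\theta(t,\lambda\omega)|^2d\omega\Big)\frac{d\lambda}\lambda+O(\sqrt D),\qquad\Theta\triangleq\omega_1^2(1-\omega_1^2)^2-\omega_1^4\omega_2^2 .
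\]
It suffices to bound the inner integral below by a positive constant, uniformly in $t$ and $\lambda\geq1$, and then to take $D$ large. The mean of $\Theta$ over the sphere is
\[
\frac1n-\frac6{n(n+2)}+\frac{15-3}{n(n+2)(n+4)}=\frac{n-2}{n(n+4)} .
\]
If $n\geq3$, then $\theta=1$ and we are done.

Let $n=2$. Then $\Theta=\omega_1^2\omega_2^2(\omega_2^2-\omega_1^2)$ has mean zero, and $\omega_1^2\Theta$ has mean $\frac3{128}-\frac5{128}=-\frac1{64}$. Let $\sigma,\sigma'$ be independent exponential variables of mean $\lambda^{-2}$, and put $\Gamma\triangleq\lambda(W(t-\sigma)-W(t-\sigma'))$. Since $W\in C^{1/2}$, we have $\E\Gamma^4\lesssim1$, and
\[
|\theta(t,\lambda\omega)|^2=\E\cos(\epsilon\omega_1\Gamma)=1-\tfrac12\epsilon^2\omega_1^2\,\E\Gamma^2+O(\epsilon^4).
\]
So the mean of $\Theta|\theta|^2$ is $\frac{\epsilon^2}{128}\E\Gamma^2+O(\epsilon^4)$, and it remains to show that $\E\Gamma^2\gtrsim1$.

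Choose $j$ with $4^j\leq\lambda<4^{j+1}$. The interval $[t-3\pi16^{-j},t]$ contains points $t_1\in2\pi16^{-j}\mathbb Z$ and $t_2=t_1+\pi16^{-j}$. In $W(t_1)-W(t_2)$ the terms of index greater than $j$ cancel, the $j$-th term is $2\cdot4^{-j}$, and the others add up to at most $\frac\pi34^{-j}$ in modulus. By H\"older continuity, $|\Gamma|\geq\frac12$ whenever $t-\sigma$ and $t-\sigma'$ lie within $c_016^{-j}$ of $t_1$ and $t_2$ respectively, for a small absolute constant $c_0$. This event has probability bounded below. \qed

\section{Proof in the case below the Lions exponent}\label{sec:below}

In this section $0<m<m_*$ and $\alpha\triangleq\frac18\min\{m,1\}$. Let
\[
\|Z\|_{\XX_t}\triangleq\sup_{0\leq s<s'\leq t}\frac{\|Z(s')-Z(s)\|_{H^\alpha}}{(s'-s)^\alpha}.
\]
Let $\XX$ be the completion, in $\|\cdot\|_\XX\triangleq\|\cdot\|_{\XX_1}$, of the smooth divergence-free fields on $[0,1]\times\T^n$ that vanish at $t=0$. For $Z\in\XX$ the function $t\mapsto\|Z\|_{\XX_t}=\|Z(\cdot\wedge t)\|_\XX$ is continuous and vanishes at $0$. By \eqref{conv} with a slightly larger exponent, $Z_\Psi\in\XX$ for bounded $\Psi$. We put $\mathsf e\triangleq\sin(x_2)e_1$.

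\subsection{Proof of Theorem \ref{below} assuming Proposition \ref{map}}

\begin{proposition}\label{map}
There are $\gamma>0$ and $C$, depending only on $n$ and $m$, with the following property. Let $L\geq1$ and $c\in[0,1]$, let $\mathcal C\subset L^2_\sigma$ be a compact subset of the closed ball of radius $L$, and put $\mathcal Z\triangleq\mathcal C\times\{Z\in\XX:\|Z\|_\XX\leq L\}$. Then there is a continuous map $\Phi:\mathcal Z\to C([0,1];L^2_\sigma)$ such that $u=\Phi(u_0,Z)$ satisfies, for $t\in(0,1]$,
\begin{enumerate}
\item[(i)] $u=e^{-tA}u_0+\cD(u,u)+Z$;
\item[(ii)] $\|u(t)-\Phi(u_0,Z')(t)\|_{L^2}\leq C\|Z-Z'\|_{\XX_t}$ whenever $\|Z'\|_\XX\le L$;
\item[(iii)] $\|u(t)\|_{L^2}\leq CL$ and $\|u(t)\|_{H^\gamma}\leq CL^2t^{-1/8}$;
\item[(iv)] $\|\cD(u,u)(t)-y_0(t)-\frac c2t^2\mathsf e\|_{L^1}\leq Ct^3$, where $y_0$ depends only on $u_0$ and $L$.
\end{enumerate}
\end{proposition}

Let $u_0$ be $\mathcal F_0$-measurable with values in $\mathcal C$. For $Z\in\XX$ set
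\[
\Psi(t,Z)\triangleq\big(1-\chi(2L^{-1}\|Z\|_{\XX_t})\big)\,G\big(\Phi(u_0,Z(\cdot\wedge t))(t)\big),
\]
which we read as zero if $\|Z\|_{\XX_t}\geq L$. By (ii), (iii) and \eqref{G},
\[
\|\Psi(t,Z)\|_{L_2}\lesssim L,\qquad\|\Psi(t,Z)-\Psi(t,Z')\|_{L_2}\lesssim\|Z-Z'\|_{\XX_t}.
\]
By \eqref{conv}, Picard iteration in $L^8(\Omega;\XX)$ gives an adapted solution of $Z=Z_{\Psi(\cdot,Z)}$. Let $\mathfrak t\triangleq1\wedge\inf\{t:\|Z\|_{\XX_t}\geq L/2\}$, which is positive. Then $u\triangleq\Phi(u_0,Z(\cdot\wedge\mathfrak t))$ is adapted by (ii), and it solves \eqref{mild} with datum $u_0$ on $[0,\mathfrak t]$. By \eqref{conv} and Chebyshev's inequality, $\mathbf P(\mathfrak t<t\mid\mathcal F_0)\leq C_1t$ for $t\leq1$, with $C_1$ independent of $L$ and $\mathcal C$. Therefore
\begin{equation}\label{Laplace}
\E[e^{-\vartheta\mathfrak t}\mid\mathcal F_0]\leq e^{-\vartheta}+C_1/\vartheta,\qquad\vartheta>0 .
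\end{equation}

Now let $u_0$ be any $\mathcal F_0$-measurable datum in $L^2_\sigma$. By inner regularity its law is carried by countably many disjoint compact sets $\mathcal C_i$, on each of which $L_i/2\leq1+\|u_0\|_{L^2}\leq L_i$ for some $L_i$. We apply the construction on each event $\{u_0\in\mathcal C_i\}$, and \eqref{Laplace} persists.

We start from $\mathcal C=\{\uin\}$ and $L=1+\|\uin\|_{L^2}$, and restart at the end of each interval with the shifted filtration and noise. This gives stopping times $0=T_0<T_1<\cdots$ and a solution $u^c$. By (iii), the radius $L$ used on $[T_k,T_{k+1}]$ is at most $C_2^k(1+\|\uin\|_{L^2})$. By \eqref{Laplace},
\[
\mathbf P(T_k\leq T)\leq e^{\vartheta T}(e^{-\vartheta}+C_1/\vartheta)^k\qquad\text{for every }\vartheta>0 .
\]
So $T_k\to\infty$, and the number of restarts before $T$ has all exponential moments. With (iii) this proves (a) and the $H^\gamma$ bound. Finally, (iv) gives almost surely
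\[
\lim_{t\to0}2t^{-2}\big(\cD(u^c,u^c)(t)-y_0(t)\big)=c\,\mathsf e .
\]
The left side is a measurable function of the path on $[0,T]$, and it is the same function for every $c$. This proves (b). \qed

\subsection{Proof of Proposition \ref{map} assuming Proposition \ref{jet}}

\subsubsection{Fields with values in a Banach algebra}
Let $\cA$ be the Banach algebra of continuous functions $f:\mathcal Z\to\R$ with finite norm
\[
\|f\|_\cA\triangleq\sup|f(u_0,Z)|+L\sup\frac{|f(u_0,Z)-f(u_0,Z')|}{\|Z-Z'\|_\XX}.
\]
We treat all $(u_0,Z)$ at once, by using fields on $[0,1]\times\T^n$ whose components take values in $\cA$. Such a field is \emph{causal} if its values at time $t$ depend on $Z$ only through $Z|_{[0,t]}$. We write $L^p(\cA)$ for the Bochner space over $\T^n$, and $\|f\|_\Lip$ for the supremum norm plus the Lipschitz constant of $(t,x)\mapsto f(t,x)\in\cA$. We also need the weaker norm
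\[
\tn f_t\triangleq\sup\|f(t;u_0,Z)\|_{L^2}+L\sup\frac{\|f(t;u_0,Z)-f(t;u_0,Z')\|_{L^2}}{\|Z-Z'\|_\XX}\lesssim\|f(t)\|_{L^2(\cA)},
\]
which, unlike the $L^2(\cA)$-norm, is finite for $f=Z$.

Let $\Xi\triangleq\{e_i\}\cup\{e_i\pm e_j:i<j\}$. The matrices $\xi\otimes\xi$, $\xi\in\Xi$, span the symmetric matrices. Each $\xi\in\Xi$ is part of an orthogonal basis $\xi=\xi_1,\xi_2,\dots,\xi_n$ contained in $\Xi$, and for scalars $f,g$,
\begin{equation}\label{polar}
-4fg\,\xi\otimes\xi=(f-g)^2\xi\otimes\xi+(f+g)^2|\xi|^2\Big(\sum_{i\geq2}\frac{\xi_i\otimes\xi_i}{|\xi_i|^2}-\mathrm{Id}\Big).
\end{equation}
This identity replaces the usual geometric lemma. Its amplitudes $f\pm g$ are linear in the factors of the stress, so no square root of a quantity depending on $Z$ is ever taken.

\begin{proposition}\label{jet}
There is $C_*=C_*(n,m)$ such that the following holds for $\Lambda\geq C_*$, $\xi\in\Xi$ and $t_*\in(0,1)$. Let $a$ be a causal scalar field that vanishes for $t\leq t_*$, and let $u$ be a causal vector field. Suppose that $\|a\|_\Lip\leq\Lambda$, and that $\|u\|_\Lip\leq\Lambda$ on $[t_*,1]$. Then there are causal fields $w$ and $r$, vanishing for $t\leq t_*$, with $w$ divergence-free and $r$ a symmetric matrix, such that
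\begin{equation}\label{jeteq}
\partial_tw+Aw+\PP\Div(u\otimes w+w\otimes u+w\otimes w)=\PP\Div(a^2\xi\otimes\xi+r)
\end{equation}
and, for all $t$,
\[
\tn w_t\leq2\tn a_t+\Lambda^{-1},\qquad\|w(t)\|_{L^1(\cA)}+\|r(t)\|_{L^1(\cA)}\leq\Lambda^{-1},\qquad\|w\|_\Lip+\|r\|_\Lip\leq\Lambda^{C_*}.
\]
\end{proposition}

\subsubsection{The initial layer}
Let $h(t)\triangleq e^{\theta\Delta}u_0$ with $\theta\triangleq(L^2t)^{1/(4n)}$. Since $H^{n+1}$ is an algebra,
\[
\|\Div(h\otimes h)\|_{H^{n+1}}\lesssim\|h\|_{H^{n+1}}\|\nabla h\|_{H^{n+1}}\lesssim L^2\theta^{-n-\frac32}e^{-\theta/4},
\]
and the right side has norm $O(L)$ in $L^2(0,1)$. Put $S\triangleq\cos(x_2)(e_1\otimes e_2+e_2\otimes e_1)$, so that $\Div S=-\mathsf e$. Define
\[
y_0\triangleq\cD(h,h),\qquad y\triangleq y_0+c\,\mathsf e\int_0^tse^{s-t}ds,\qquad d\triangleq(e^{-tA}u_0-h)+(y+Z).
\]
Then $\partial_ty+Ay+\PP\Div(h\otimes h+ctS)=0$. As $2m\leq n$, it follows that $\|y\|_\XX\lesssim\|y\|_{H^1_tH^1_x}\lesssim L$. Write $Q(f)\triangleq(h+f)\otimes(h+f)-h\otimes h$. If
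\begin{equation}\label{veq}
\partial_tv+Av+\PP\Div\big(Q(d+v)-ctS\big)=0,\qquad v(0)=0,
\end{equation}
then $u\triangleq h+d+v$ satisfies (i), with $\cD(u,u)=y+v$.

Let $t_0\triangleq1$ and $t_q\triangleq(C_0L)^{-b^{q-1}}$ for $q\geq1$. The constants $b\geq2$ and $M\geq1$ are chosen below, and $C_0$ is taken large after them. Until then, implicit constants and exponents denoted by $C$ do not depend on $b$, $M$ or $C_0$. No constant depends on $L$ or $\mathcal C$.

Let $J_q$ be a space-time mollification at scale $t_q^{1/\alpha}$ that uses only past times, paths being extended by zero to $t<0$. Define
\[
\chi_q(t)\triangleq\chi\big(t/(2t_q)\big),\qquad d_q\triangleq\chi_q\big(e^{-tA}u_0-h+J_q(y+Z)\big).
\]
Thus $\chi_0=0$ and $d_0=0$. For $q\geq1$ the field $d_q$ is causal, $\|d_q\|_\Lip\leq t_q^{-C}$, and $\|h\|_\Lip\leq t_q^{-C}$ on $[t_q,1]$. Set
\[
\omega_q\triangleq\sup_{u_0\in\mathcal C,\ t\leq1\wedge4t_q}\big(t^\alpha+L^{-1}\|e^{-tA}u_0-h(t)\|_{L^2}\big),\qquad\epsilon_q(t)\triangleq t_q+\omega_q\big(1-\chi(t/(4t_q))\big).
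\]
Then $\omega_q\leq3$, and $\omega_q\to0$ because $\mathcal C$ is compact. Treating $t\leq4t_q$ and $t\geq4t_q$ separately, we find
\begin{equation}\label{dq}
\tn{d-d_q}_t+\tn{d-d_{q+1}}_t\lesssim L\epsilon_q(t).
\end{equation}
We have $\epsilon_q(t)=t_q$ for $t\geq8t_q$, and each $t$ lies in at most two of the intervals $(t_{q+1},8t_q)$. Hence
\begin{equation}\label{sum}
\sum_{q\geq q_0}\epsilon_q(t)^{\frac12}1_{\{t>t_{q+1}\}}\leq2t_{q_0}^{\frac12}+2\omega_{q_0}^{\frac12}\qquad\text{for all }t\text{ and }q_0 .
\end{equation}

\subsubsection{The iteration}
Starting from $v_0=0$ and $r_0=0$, we construct causal fields $v_q$ (divergence-free) and $r_q$ (symmetric) that vanish for $t\leq t_q$ and satisfy
\begin{gather}
\partial_tv_q+Av_q+\PP\Div\big(Q(d_q+v_q)-c\chi_qtS\big)=\PP\Div r_q,\label{it1}\\
\tn{v_q}_t\leq ML,\qquad\|r_q(t)\|_{L^1(\cA)}\leq t_q,\qquad\|v_q\|_\Lip+\|r_q\|_\Lip\leq t_{q+1}^{-1},\label{it2}\\
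\tn{v_{q+1}-v_q}_t\lesssim L(M\epsilon_q(t))^{\frac12},\qquad\|(v_{q+1}-v_q)(t)\|_{L^1(\cA)}\leq t_{q+1}^3.\label{it3}
\end{gather}

Suppose that level $q$ has been reached. Replacing $d_q,\chi_q$ by $d_{q+1},\chi_{q+1}$ in \eqref{it1} changes the stress to $R\triangleq\tilde r+f\otimes f'+f'\otimes f$, where
\[
\tilde r\triangleq r_q-c(\chi_{q+1}-\chi_q)tS,\qquad f\triangleq d_{q+1}-d_q,\qquad f'\triangleq h+v_q+\tfrac12(d_q+d_{q+1}).
\]
Both $\tilde r$ and $f$ vanish for $t\leq2t_{q+1}$, and $\|\tilde r(t)\|_{L^1(\cA)}\lesssim t_q$. Introduce the real-valued functions
\[
\tilde\chi\triangleq\chi(t/t_{q+1}),\qquad\rho\triangleq t_q+\|\tilde r(t,x)\|_\cA,\qquad\kappa\triangleq(\epsilon_q(t)/M)^{\frac12},
\]
none of which depends on $(u_0,Z)$. We factor
\[
\tilde r=(\tilde\chi\rho^{\frac12})(\rho^{-\frac12}\tilde r),\qquad f\otimes f'=(\kappa^{-1}f)\otimes(\tilde\chi\kappa f').
\]
Each of the four factors is causal and vanishes for $t\leq t_{q+1}$. By \eqref{dq} and \eqref{it2}, each satisfies
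\begin{equation}\label{amp}
\tn{\cdot}_t\lesssim L(M\epsilon_q(t))^{\frac12},\qquad\|\cdot\|_\Lip\leq t_{q+1}^{-C}.
\end{equation}
We expand $R$ in the matrices $\xi\otimes\xi$ and apply \eqref{polar}. This gives $J=J(n)$ directions $\xi^{(j)}\in\Xi$ and amplitudes $a_j$ such that $R+\sum_{j\leq J}a_j^2\,\xi^{(j)}\otimes\xi^{(j)}$ is a scalar field times the identity, and so is annihilated by $\PP\Div$. The $a_j$ are fixed linear combinations of components of the four factors, so they satisfy \eqref{amp} too.

Let $\Lambda_1\triangleq t_{q+1}^{-C_3}$ with $C_3=C_3(n,m)\geq4$ large, and let $\Lambda_{j+1}\triangleq\Lambda_j^{C_*+1}$. For $j=1,\dots,J$ in turn, apply Proposition \ref{jet} with $a_j$, $\xi^{(j)}$, $\Lambda_j$, $t_*=t_{q+1}$ and
\[
u=h+d_{q+1}+v_q+w^{(1)}+\dots+w^{(j-1)},
\]
and call the result $(w^{(j)},r^{(j)})$. Put $v_{q+1}\triangleq v_q+\sum_jw^{(j)}$ and $r_{q+1}\triangleq\sum_jr^{(j)}$.

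Adding the identities \eqref{jeteq} gives \eqref{it1} at level $q+1$. Since $\sum_j\Lambda_j^{-1}\leq t_{q+1}^3$, we obtain \eqref{it3} and the second bound in \eqref{it2}. The Lipschitz norms add up to at most $\Lambda_{J+1}$, which equals $t_{q+2}^{-1}$ if we choose $b\triangleq C_3(C_*+1)^J$. Finally, \eqref{it3} and \eqref{sum} give $\tn{v_{q+1}}_t\lesssim M^{1/2}L$, which is at most $ML$ once $M$ is fixed large. This closes the induction.

\subsubsection{The limit}
By \eqref{sum} and \eqref{it3}, $v_q$ converges in $\sup_t\tn\cdot_t$ to a causal limit $v$. By \eqref{dq}, $d_q\to d$ in the same norm, so $v$ solves \eqref{veq}. The map $\Phi\triangleq h+d+v$ is continuous, because $v$ is a uniform limit of continuous maps $\mathcal Z\to C([0,1];L^2_\sigma)$. It satisfies (i) and $\tn\Phi_t\lesssim L$. This gives the first bound in (iii). It also gives (ii), since by causality we may replace $Z$ and $Z'$ by the paths stopped at $t$. Property (iv) follows from $\cD(u,u)=y+v$ and
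\[
\|v(t)\|_{L^1}\leq\sum_{q:\,t_{q+1}<t}t_{q+1}^3\leq2t^3 .
\]

Take $\gamma\triangleq\min\{\alpha,\frac1{8b^2}\}$. For $q\geq1$, interpolation between \eqref{it3} and the Lipschitz bound gives
\[
\|(v_{q+1}-v_q)(t)\|_{H^\gamma}\lesssim L\,\epsilon_q(t)^{\frac38}\,t_q^{-\frac18}\,1_{\{t>t_{q+1}\}} .
\]
This is $Lt_q^{1/4}$ when $t\geq8t_q$, and it is $O(Lt^{-1/8})$ for the at most two other non-zero terms. The term $q=0$ is $O(L^2)$. Since $\|e^{-tA}u_0+y(t)+Z(t)\|_{H^\gamma}\lesssim Lt^{-1/16}$, (iii) follows. \qed

\subsection{Proof of Proposition \ref{jet}}

\subsubsection{Choice of parameters}
Let $s\triangleq\max\{2m-1,0\}$. The hypothesis $m<m_*$ means that $s<\frac n2$, so we can fix an integer $N\geq3$ with $(N+1)s+2\leq\frac{nN}2$. For an integer $\sigma\geq2$, to be chosen last, set
\[
r_\perp\triangleq\sigma^{-N},\quad r_\parallel\triangleq\sigma^{2-N},\quad\lambda\triangleq\sigma^{N+1},\quad\nu\triangleq r_\parallel r_\perp^{n-1},\quad\mu\triangleq\sigma\nu^{-\frac12}.
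\]
Then
\begin{equation}\label{param}
\lambda^s\nu^{\frac12}\leq\sigma^{-1}.
\end{equation}

Let $T$ be a Fourier multiplier that annihilates constants, whose symbol is smooth away from the origin and homogeneous of degree at most $s'\in[0,n)$. Young's inequality, which holds for Banach-valued functions, gives
\[
\|\Delta_jTf\|_{L^p(\cA)}\lesssim2^{js'}\min\{\|f\|_{L^p(\cA)},2^{-jn}\|\nabla^nf\|_{L^p(\cA)}\}.
\]
Hence, for $1\leq p\leq\infty$,
\begin{equation}\label{mult}
\|Tf\|_{L^p(\cA)}\lesssim\lambda^{s'}\log\lambda\,\big(\|f\|_{L^p(\cA)}+\lambda^{-n}\|\nabla^nf\|_{L^p(\cA)}\big).
\end{equation}
We use the operator $\cR f\triangleq\Delta^{-1}(\nabla\PP f+(\nabla\PP f)^T)$. Its values are symmetric matrices, and $\Div\cR f=\PP\PP_{\neq0}f$.

\subsubsection{Mollification}
Let $\bar a$ be the space-time mollification of $a$ at scale $\Lambda^{-5}$, using only past times. It and its derivatives are causal and vanish for $t\leq t_*$. Pointwise, $\|a-\bar a\|_\cA\lesssim\Lambda^{-4}$, and the derivatives of order $k$ are $O(\Lambda^{5k+1})$. Only boundedly many derivatives are used below. We write $F\preceq F'$ for $F\leq\Lambda^CF'$ with $C=C(n,m)$.

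\subsubsection{Perturbation}
Fix $\varphi\in C_c^\infty((-1,1)^n)$ with $\int(\partial_2\varphi)^2=(2\pi)^n$. For $F=\varphi$ and $F=\partial_2\varphi$, take the $2\pi$-periodization in $z$ of $\nu^{-1/2}F(z_1/r_\parallel,z_2/r_\perp,\dots,z_n/r_\perp)$ and evaluate it at $z_i=\sigma\xi_i\cdot(x+\mu t\xi)$. Call the resulting real-valued functions $\tilde g$ and $g$ respectively. A non-singular integer matrix preserves the Haar measure of $\T^n$, so $g^2$ has mean one. Moreover,
\[
\xi_2\cdot\nabla\tilde g=\lambda|\xi_2|^2g,\qquad\partial_t=\mu\,\xi\cdot\nabla\ \text{ on }g\text{ and }\tilde g,
\]
\begin{equation}\label{g}
\|\nabla^k(\xi\cdot\nabla)^lg\|_{L^p}+\|\nabla^k(\xi\cdot\nabla)^l\tilde g\|_{L^p}\lesssim\lambda^k(\lambda\sigma^{-2})^l\nu^{\frac1p-\frac12}.
\end{equation}
The function $g$ is $(2\pi/\sigma)$-periodic, and $\nabla\Delta^{-1}$ is bounded on $L^1$. So $\Gamma\triangleq\nabla\Delta^{-1}(g^2-1)$ satisfies
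\begin{equation}\label{Gamma}
\Div\Gamma=g^2-1,\qquad\|\nabla^k\Gamma\|_{L^1}\lesssim\sigma^{-1}\lambda^k .
\end{equation}
We define $w\triangleq w^{(p)}+w^{(c)}+w^{(t)}$ by
\begin{gather*}
w^{(p)}\triangleq\bar ag\xi,\qquad w^{(p)}+w^{(c)}\triangleq\frac1{\lambda|\xi_2|^2}\Div\big(\bar a\tilde g\,(\xi\otimes\xi_2-\xi_2\otimes\xi)\big),\\
w^{(t)}\triangleq-\mu^{-1}\PP\PP_{\neq0}\big(\bar a^2(g^2-1)\xi\big).
\end{gather*}
Then $w$ is divergence-free, and $\lambda|\xi_2|^2w^{(c)}=\tilde g(\xi_2\cdot\nabla\bar a)\xi-(\xi\cdot\nabla(\bar a\tilde g))\xi_2$. By \eqref{param}--\eqref{g},
\begin{equation}\label{w}
\begin{gathered}
\|w^{(p)}\|_{L^2(\cA)}\preceq1,\qquad\|w^{(p)}\|_{L^1(\cA)}\preceq\sigma^{-1},\qquad\|w^{(c)}\|_{L^2(\cA)}\preceq\sigma^{-2},\\
\|w^{(t)}\|_{L^2(\cA)}\preceq\mu^{-1}\nu^{-\frac12}\log\lambda=\sigma^{-1}\log\lambda .
\end{gathered}
\end{equation}
For a real-valued $f\in C^1(\T^n)$, \eqref{Gamma} gives
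\[
\int f^2g^2=\int f^2-\int\Gamma\cdot\nabla(f^2)\leq\|f\|^2_{L^2}+C\sigma^{-1}\|f\|^2_{C^1}.
\]
We apply this to $\bar a(t;u_0,Z)$ and to its difference quotients in $Z$. Together with \eqref{w} and $|\xi|\leq2$, this yields
\begin{equation}\label{wL2}
\tn w_t\leq2\tn a_t+C\Lambda^{-4}+\Lambda^C\sigma^{-\frac12}.
\end{equation}

\subsubsection{Reynolds stress}
Put $\phi\triangleq(\xi\cdot\nabla-\mu^{-1}\partial_t)\bar a^2$. Since $\xi\cdot\nabla-\mu^{-1}\partial_t$ annihilates $g$,
\[
\partial_tw^{(t)}+\PP\Div(w^{(p)}\otimes w^{(p)}-\bar a^2\xi\otimes\xi)=\PP\PP_{\neq0}\big(\phi(g^2-1)\xi\big).
\]
By \eqref{Gamma}, $\phi(g^2-1)\xi=\Div(\phi\,\xi\otimes\Gamma)-(\Gamma\cdot\nabla\phi)\xi$. Thus \eqref{jeteq} holds with
\begin{align*}
r\triangleq{}&\cR Aw+\cR\partial_t(w^{(p)}+w^{(c)})+\cR\big(\Div(\phi\,\xi\otimes\Gamma)-(\Gamma\cdot\nabla\phi)\xi\big)\\
&+\big(u\otimes w+w\otimes u+w\otimes w-w^{(p)}\otimes w^{(p)}\big)+(\bar a^2-a^2)\xi\otimes\xi .
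\end{align*}
We estimate the five terms in $L^1(\cA)$, applying \eqref{mult} to $\cR A$ with $s'=s$, and to $\cR\Div$ and $\cR$ with $s'=0$. By \eqref{param} and \eqref{g},
\begin{align*}
\|\cR Aw\|_{L^1(\cA)}&\preceq\lambda^s(\nu^{\frac12}+\mu^{-1})\log\lambda\preceq\sigma^{-1}\log\lambda,\\
\|\cR\partial_t(w^{(p)}+w^{(c)})\|_{L^1(\cA)}&\preceq\lambda^{-1}(1+\mu\lambda\sigma^{-2})\nu^{\frac12}\log\lambda\preceq\sigma^{-1}\log\lambda .
\end{align*}
The third term obeys the same bound by \eqref{Gamma}. So do the fourth term and $w$ itself, by \eqref{w}. The fifth is $O(\Lambda^{-3})$.

Now take $\sigma=\lceil\Lambda^{C'}\rceil$ with $C'=C'(n,m)$ large. These bounds and \eqref{wL2} give the first two estimates of the proposition. By \eqref{g}, and by \eqref{mult} with $p=\infty$ applied also to first derivatives, $\|w\|_\Lip+\|r\|_\Lip$ is at most a fixed power of $\sigma$. This gives the third. Every operation applied to $\bar a$ and $u$ is local in time, so $w$ and $r$ are causal and vanish for $t\leq t_*$. \qed

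\section{Appendix}

\subsection{Past results}
We use the following case of \cite[Theorem 1.1]{LR10}. Let $\mathcal V\subset\mathcal H\subset\mathcal V^*$ be a Gelfand triple of separable Hilbert spaces and let $G:\mathcal H\to L_2(\mathfrak U,\mathcal H)$ be Lipschitz. Let $F:\mathcal V\to\mathcal V^*$ be continuous, with
\begin{gather}
\langle F(u),u\rangle\leq C\|u\|^2_{\mathcal H}-C^{-1}\|u\|_{\mathcal V}^2,\qquad\|F(u)\|_{\mathcal V^*}\leq C\|u\|_{\mathcal V}(1+\|u\|_{\mathcal H}),\notag\\
\langle F(u)-F(v),u-v\rangle\leq C(1+\|v\|^2_{\mathcal H}\|v\|^2_{\mathcal V})\|u-v\|^2_{\mathcal H}.\label{mono}
\end{gather}
Then, on any stochastic basis and for any bounded $\mathcal F_0$-measurable datum, $du=F(u)dt+G(u)dB$ has an adapted solution with paths in $C_t\mathcal H\cap L^2_{\mathrm{loc}}\mathcal V$, and $\sup_{t\leq T}\|u\|_{\mathcal H}$ has all moments.

\begin{lemma}\label{energy}
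If $m\geq m_*$, this result applies to \eqref{SNS} with $\mathcal H=L^2_\sigma$, $\mathcal V=H^m\cap L^2_\sigma$ and $F(u)=-Au-\PP\Div(u\otimes u)$.
\end{lemma}

\begin{proof}
The first two conditions follow from \eqref{Dquad}, interpolation and $\langle\Div(u\otimes u),u\rangle=0$. For the same reasons, with $w=u-v$,
\[
|\langle\Div(u\otimes u-v\otimes v),w\rangle|=|\langle\Div(v\otimes w),w\rangle|\lesssim\|v\|_{\mathcal H}^{\frac12}\|v\|_{\mathcal V}^{\frac12}\|w\|_{\mathcal H}^{\frac12}\|w\|_{\mathcal V}^{\frac32}.
\]
Young's inequality gives \eqref{mono}.
\end{proof}

\subsection{Proof of Theorem \ref{unique}}
Existence is Lemma \ref{energy}. Let $u$ be any solution in the stated class, and fix $T$. By \eqref{conv} and localization, $z\triangleq e^{-tA}\uin+Z_{G(u)}$ lies in $\mathcal E$ almost surely, and $u=z+\cD(u,u)$. We show, path by path, that $u\in Y\triangleq L^4_tH^{m_*/2}$.

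Suppose that $m>m_*$. Since $L^1\subset H^{-\frac n2-(m-m_*)}$, maximal regularity gives $\cD(u,u)\in L^4_tH^{m-m_*}$. So $u\in L^4_tH^s$ for some $s>0$. Finitely many applications of \eqref{Dlin} then give $u\in Y$.

Suppose that $m=m_*$ and $u\in L^2_tH^\gamma$, where we may assume $\gamma\leq m/2$. The path is compact in $L^2$, so $u^\flat\triangleq u-\PP_{<N}u$ is small in $L^\infty_tL^2$ for large $N$. By \eqref{Dlin}, $\cD(u^\flat,\cdot)$ then has norm at most $\frac12$ both on $L^2_tH^\gamma$ and on $Y$. We have
\[
u-\cD(u^\flat,u)=z+\cD(\PP_{<N}u,u),
\]
and the right side lies in $Y$ because $\PP_{<N}u\otimes u\in L^\infty_tL^2$. The Neumann series converges in both spaces, so $u\in Y$.

In both cases \eqref{Dquad} now gives $u\in\mathcal E$. If $u$ and $v$ are two such solutions driven by the same noise, It\^o's formula, \eqref{G} and \eqref{mono} show that
\[
\exp\Big(-C\int_0^t\big(1+\|v\|^2_{L^2}\|v\|^2_{H^m}\big)ds\Big)\|u(t)-v(t)\|_{L^2}^2
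\]
is a non-negative local supermartingale starting from zero. Hence $u=v$. Uniqueness in law follows from the Yamada-Watanabe theorem in the variational setting \cite{RSZ08}. \qed

\end{document}
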